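\documentclass[reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\spt}{\operatorname{spt}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Failure of Marstrand's theorem in Heisenberg groups]{Tangents of embeddings and the failure of Marstrand's density theorem in Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

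\begin{abstract}
We show that Marstrand's density theorem fails in Carnot groups, even for geodesic distances. For every non-integer $\alpha>1$ and all large $n$, we construct a sub-Finsler Carnot--Carath\'eodory distance on the Heisenberg group $\HH^n$ and a measure which gives mass exactly $r^\alpha$ to every ball of radius $r$ centered on its support. The horizontal norm is read off from the rescalings of a single map, taken at all basepoints and all scales.

At the endpoint $\alpha=1$, we use tangents with values in an ultrapower to determine the Banach spaces in which existence of the density implies rectifiability. They are exactly the spaces of non-trivial type.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A non-zero measure $\mu$ on a metric space is \emph{$\alpha$-regular} if the density
\[
\lim_{r\to0}\frac{\mu(B(x,r))}{r^\alpha}
\]
exists and is positive and finite for $\mu$-a.e.\ $x$. It is \emph{$\alpha$-uniform} if $\mu(B(x,r))=r^\alpha$ for all $x\in\spt\mu$ and $r>0$. Marstrand \cite{Mar64} proved that $\alpha$-regular measures exist in Euclidean space only when $\alpha$ is an integer. Preiss \cite{Pre87} proved that they are then rectifiable; the case $\alpha=1$ goes back to Besicovitch and Moore \cite{Moo50}.

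These theorems depend on the exact shape of the balls, and do not transfer under bi-Lipschitz maps. Extending them to other geometries has therefore been slow. Lorent \cite{Lor07} obtained a partial version of Marstrand's theorem for polytopes, and Del Nin and Merlo \cite{DM25} proved it for all norms in the plane. In the Heisenberg groups $\HH^n$, Chousionis and Tyson \cite{CT15} proved it for the Kor\'anyi distance, following the method of Kirchheim and Preiss \cite{KP02}; see also \cite{CMT20}. Julia and Merlo \cite{JM22} showed that every homogeneous group has a distance for which sets of Hausdorff density one have integer dimension. Bate \cite{Bate25} showed that $1$-regular measures are rectifiable in doubling geodesic spaces, in uniformly convex Banach spaces, and for every homogeneous distance on the Heisenberg group.

The proof in \cite{CT15} relies on the polynomial form of the Kor\'anyi gauge. To our knowledge it has remained open whether Marstrand's theorem holds for all homogeneous distances on Carnot groups, or at least for the Carnot--Carath\'eodory distances, which are the non-commutative analogues of norms. In this article we answer both questions in the negative.

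For Theorem \ref{thm:banach} and the necessity in Corollary \ref{cor:range} we use the work of Cakovi\'c and Soultanis \cite{CS26} on tangents of \emph{mapping packages}. There, a map into an arbitrary Banach space is blown up through its graph, and its tangents form a compact family which is invariant under rescaling and change of basepoint (Preiss's phenomenon). For the inclusion map of a regular measure, this produces isometric copies of uniform measures in an ultrapower of the ambient space. We use this principle to restrict the regular measures in a given space.

\subsection{Marstrand's theorem in Heisenberg groups}
A norm on the horizontal layer of $\HH^n$ determines a \emph{sub-Finsler Carnot--Carath\'eodory distance}, see Section \ref{sec:heis}. This distance is geodesic, left invariant and homogeneous under dilations. Our main result is the following.

\begin{theorem}\label{thm:main}
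Let $\alpha>1$ be a non-integer. There exists $n_0=n_0(\alpha)$ such that, for every $n\ge n_0$, there are a sub-Finsler Carnot--Carath\'eodory distance on $\HH^n$ and a non-zero Radon measure $\mu$ on $\HH^n$ with
\[
\mu(B(x,r))=r^\alpha\quad\text{for all }x\in\spt\mu\text{ and }r>0.
\]
\end{theorem}

Thus, on one and the same group, Marstrand's theorem holds for the Kor\'anyi distance and fails for a bi-Lipschitz equivalent geodesic distance. The range of exponents is optimal.

\begin{corollary}\label{cor:range}
Let $\alpha>0$. Some sub-Finsler Heisenberg group carries an $\alpha$-regular measure if and only if $\alpha\ge1$.
\end{corollary}

The dimension $n_0$ is large, and our norms are neither smooth nor strictly convex. Theorem \ref{thm:main} does not decide the question in $\HH^1$, or for the sub-Riemannian distance.

We briefly describe the proof. The dyadic group $\Sigma$ from \cite{Bate25} carries a $1$-uniform measure. For $1<p<2$, its $1/p$-snowflake is $p$-uniform and embeds isometrically in $\ell_p$. We fold the coordinates modulo $m$, as in Assouad's theorem \cite{Ass83} and its almost isometric versions \cite{GK15}, and get an almost isometric map $z:\Sigma\to\ell_p^m$. We also define a vertical coordinate $t:\Sigma\to\R$. The key point is that, on unit spheres and simultaneously for all basepoints and scales, the rescalings of $t$ are a function of the rescalings of $z$, and this function has small local slope (Lemma \ref{lem:decode}). Hence the rescaled graphs of $(z,t)$ can all lie on one unit sphere. To obtain a geodesic distance with this property, we attach to each value of the rescalings of $z$ a loop in auxiliary horizontal directions. The loop encloses the required area, and any mixing of different loops loses area (Proposition \ref{prop:sphere}).

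\subsection{The endpoint $\alpha=1$ in Banach spaces}
For $p=1$ the construction must break down, by the results of \cite{Bate25} quoted above. In Banach spaces, on the other hand, the possibility of realizing $\Sigma$ as a tangent leads to a characterization. A measure is \emph{$1$-rectifiable} if it is concentrated on countably many Lipschitz images of subsets of $\R$.

\begin{theorem}\label{thm:banach}
For a Banach space $V$ the following are equivalent.
\begin{itemize}
\item[(i)] $V$ has non-trivial Rademacher type;
\item[(ii)] every $1$-regular measure on $V$ is $1$-rectifiable.
\end{itemize}
If $V$ has trivial type, it carries a compactly supported measure which has $1$-density equal to $1$ at every point of its support, and which vanishes on all Lipschitz images of subsets of $\R$.
\end{theorem}

In particular, (ii) is invariant under renorming. The implication (i)$\Rightarrow$(ii) extends Bate's theorem for uniformly convex spaces, and rests on his classification of $1$-uniform spaces. The converse combines James's blocking argument \cite{Jam64} with a slow passage between finite dimensional subspaces, an idea used for Hilbertian sets in \cite{COO22}.

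\section{Preliminaries}

All measures are Borel, finite on bounded sets, and concentrated on a separable set. Balls are open, and $\omega$ is a fixed non-principal ultrafilter on $\N$.

\subsection{Tangents of mapping packages}
Let $(X,\mu)$ be a complete metric measure space and $f:X\to V$ a Lipschitz map into a Banach space. For $x\in\spt\mu$ and $r>0$ set
\[
T_{x,r}X=\Big(r^{-1}X,\frac{\mu}{\mu(B(x,r))},x\Big),\qquad T_{x,r}f=\frac{f-f(x)}{r}:T_{x,r}X\to V.
\]
Tangents of $X$ and of $f$ at $x$ are pointed measured Gromov limits of these rescalings along sequences $r_i\to0$. We identify a tangent space with the support of its measure. We use the following case of \cite[Theorems 1.1 and 1.4]{CS26}. Its first part, which only concerns spaces, has earlier versions, for instance in \cite{Bate22}.

\begin{theorem}\label{thm:CS}
Suppose that $\limsup_{r\to0}\mu(B(x,2r))/\mu(B(x,r))<\infty$ almost everywhere. Then the following hold for $\mu$-a.e.\ $x$.
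\begin{itemize}
\item[(i)] $X$ has a tangent at $x$. If $(Y,\nu,o)$ is a tangent at $x$, then so is $T_{y,r}Y$ for all $y\in Y$ and $r>0$.
\item[(ii)] If $T_{x,r_i}X\to(Y,\nu,o)$, then $f$ has a tangent $f_\omega:Y\to V^\omega$ with values in the ultrapower of $V$. It is given by $f_\omega(y)=[T_{x,r_i}f(x_i)]_\omega$ whenever $x_i\in T_{x,r_i}X$ converge to $y$.
\end{itemize}
\end{theorem}

\begin{proposition}\label{prop:tan}
Let $\mu$ be $\alpha$-regular on $X$, with $\alpha>0$. Then $\alpha\ge1$, and for $\mu$-a.e.\ $x$ every tangent $(Y,\nu,o)$ at $x$ is $\alpha$-uniform. If $X$ is a subset of a Banach space $V$, then $Y$ embeds isometrically in $V^\omega$.
\end{proposition}

\begin{proof}
Theorem \ref{thm:CS} applies to regular measures. If the density at $x$ exists and is positive and finite, every tangent at $x$ satisfies $\nu(B(o,r))=r^\alpha$ for all $r$. Applying this to $T_{y,1}Y$ gives $\nu(B(y,r))=\nu(B(y,1))r^\alpha$. Comparing large balls centered at $o$ and at $y$ shows that $\nu(B(y,1))=1$. Thus $\nu$ is $\alpha$-uniform.

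If $d(o,y)=R>0$, then $r^\alpha=\nu(B(y,r))\le(R+r)^\alpha-(R-r)^\alpha$ for small $r$, which forces $\alpha\ge1$. Finally, if $f$ is the inclusion map, the formula in Theorem \ref{thm:CS}(ii) shows that $f_\omega$ is isometric.
\end{proof}

\subsection{Heisenberg groups}\label{sec:heis}
Let $(\mathbb V,\Omega)$ be a real symplectic vector space of dimension $2n$. The Heisenberg group $\HH^n$ is $\mathbb V\times\R$ with the product and dilations
\[
(w,t)(w',t')=\big(w+w',\,t+t'+\tfrac12\Omega(w,w')\big),\qquad \delta_r(w,t)=(rw,r^2t).
\]
For a Lipschitz curve $\gamma:[0,1]\to\mathbb V$ with $\gamma(0)=0$, put $A(\gamma)=\frac12\int_0^1\Omega(\gamma,\dot\gamma)\ud s$. Let $K\subset\mathbb V$ be the unit ball of a norm. Define $N_K(w,t)$ as the infimum of the $K$-lengths of the curves from $0$ to $w$ with $A(\gamma)=t$. The sub-Finsler Carnot--Carath\'eodory distance is $d_K(g,g')=N_K(g^{-1}g')$. The function $N_K$ is symmetric and subadditive, and $N_K\circ\delta_r=rN_K$.

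On $\C^N$ we use the form $\Omega(\zeta,\zeta')=\operatorname{Im}\sum_j\bar\zeta_j\zeta_j'$ and the Euclidean norm $|\cdot|$. The next lemma is Hurwitz's proof of the isoperimetric inequality.

\begin{lemma}\label{lem:area}
Let $\zeta:[0,1]\to\C^N$ be a closed Lipschitz curve, and write $\dot\zeta=\sum_{k\ne0}a_ke^{2\pi iks}$. Then
\begin{equation}\label{eq:area}
4\pi A(\zeta)=\sum_{k\neq0}\frac{|a_k|^2}{k}\le\frac12|a_1|^2+\frac12\int_0^1|\dot\zeta|^2\ud s,
\qquad
4\pi A(\zeta)\le\Big(\int_0^1|\dot\zeta|\ud s\Big)^2.
\end{equation}
\end{lemma}

\begin{proof}
The identity and the first inequality follow from Parseval's formula. They give $4\pi A(\zeta)\le\int|\dot\zeta|^2$. Applying this to the constant speed parametrization yields the second inequality.
\end{proof}

\subsection{The dyadic group}
Let $\Sigma$ be the set of sequences $h\in\{0,1\}^\Z$ with $h_i=0$ for all sufficiently negative $i$. It is a group under coordinatewise addition modulo $2$, with the complete invariant metric
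\[
D(h,h')=\sum_i2^{-i}|h_i-h_i'|.
\]
The map $h\mapsto D(0,h)$ is binary expansion, so it sends a suitably normalized Haar measure $\nu_\Sigma$ to Lebesgue measure on $[0,\infty)$. Hence $\nu_\Sigma$ is $1$-uniform for $D$. For $p\geq1$ it is $p$-uniform for the metric $D^{1/p}$.

\section{Rescalings of a folded embedding}\label{sec:fold}

Throughout Sections \ref{sec:fold} and \ref{sec:norm} we fix $p\in(1,2)$ and write
\[
d=D^{1/p},\qquad \rho=2^{-1/p},\qquad \tau_0=\frac{\rho^2(1-2\rho^2)}{1-\rho^2}.
\]
Note that $\rho^2<\frac12<\rho$, so $\tau_0>0$. Let $\|\cdot\|$ be the norm of $\ell_p^m$. Its standard basis $(e_{[i]})$ is indexed by the residue classes $[i]$ modulo $m$. Define $z:\Sigma\to\ell_p^m$ and $t:\Sigma\to\R$ by
\[
z(h)=(1-\rho^m)\sum_i\rho^ih_ie_{[i]},\qquad t(h)=\sum_i\rho^{2i}h_i .
\]

For $h\ne h'$, the increments of $z$ and $t$ and the distance $d(h,h')$ depend only on the integer valued sequence $\eps=h'-h\in\{-1,0,1\}^\Z$. We write them as
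\[
z(\eps)=(1-\rho^m)\sum_i\rho^i\eps_ie_{[i]},\qquad t(\eps)=\sum_i\rho^{2i}\eps_i,\qquad d(\eps)=\Big(\sum_i2^{-i}|\eps_i|\Big)^{1/p}.
\]
Let $j(\eps)$ be the first index with $\eps_j\ne0$, and let $\mathcal P$ be the set of those $\eps$ with $\eps_{j(\eps)}=1$. For $\eps\in\mathcal P$ set
\[
\hat z(\eps)=\frac{z(\eps)}{d(\eps)},\qquad \tau(\eps)=\frac{t(\eps)}{d(\eps)^2},\qquad S=\hat z(\mathcal P).
\]
We have $\hat z(h'-h)=T_{h,r}z(h')$ with $r=d(h,h')$. Thus $S\cup(-S)$ is the set of values taken on unit spheres by the rescalings of the mapping package $z$, at all basepoints and scales.

Given $k_0\in\N$, the \emph{type} of $\eps\in\mathcal P$ is $([j],\eps_{j+1},\dots,\eps_{j+k_0})$, where $j=j(\eps)$. There are finitely many types.

\begin{lemma}\label{lem:decode}
For every $\vartheta>0$ there exist $k_0\in\N$ and $\delta\in(0,\frac1{15})$, depending only on $p$ and $\vartheta$, with the following property. If $m>k_0$ and $\rho^m\le\frac1{100}$, then for all $\eps,\eps'\in\mathcal P$:
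\begin{itemize}
\item[(i)] $1-3\rho^m\le\|\hat z(\eps)\|\le1$ and $\tau_0\le\tau(\eps)\le2$;
\item[(ii)] $\|\hat z(\eps)+\hat z(\eps')\|>\delta$, and if the types differ then also $\|\hat z(\eps)-\hat z(\eps')\|>\delta$;
\item[(iii)] if the types agree, then $|\tau(\eps)-\tau(\eps')|\le\vartheta\|\hat z(\eps)-\hat z(\eps')\|$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop $\eps$ from the notation, and mark the quantities belonging to $\eps'$ by a prime. Since $\rho>\frac12$, we can choose $k_0\geq1$ so that
\begin{equation}\label{eq:k0}
12\cdot2^{-k}\le\vartheta\big(\tfrac14\rho^k-2^{1-k}\big)\quad\text{for all }k>k_0 .
\end{equation}
Put $\delta=\rho^{k_0}/15$.

\textsc{Step 1.} Suppose that $i$ is the first index in its residue class with $\eps_i\ne0$. Summing geometric series gives
\begin{equation}\label{eq:class}
(1-2\rho^m)\rho^i\le|z_{[i]}|\le\rho^i,\qquad 2^{-i}\le\sum_{l\in[i]}2^{-l}|\eps_l|\le\frac{2^{-i}}{1-2^{-m}} .
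\end{equation}
Since $\rho^p=\frac12$ and $2^{-m}\le\rho^m$, it follows that $(1-3\rho^m)d\le\|z\|\le d$. Moreover,
\[
\rho^j\le d\le\rho^{j-1},\qquad \rho^{2j}\,\frac{1-2\rho^2}{1-\rho^2}\le t\le 2\rho^{2j}.
\]
This proves (i).

\textsc{Step 2.} By \eqref{eq:class} we have $\hat z_{[j]}\ge(1-2\rho^m)\rho\ge0.49$, and $|\hat z_{[j+r]}|\le\rho^r$ for $1\le r<m$. Suppose $[j]\ne[j']$. After interchanging $\eps$ and $\eps'$ if necessary, $[j']=[j+r]$ with $m/2\le r<m$. The coordinate $[j']$ then shows that $\|\hat z\pm\hat z'\|\ge0.49-\rho^{m/2}\geq0.39$. If $[j]=[j']$, the same coordinate gives $\|\hat z+\hat z'\|\ge0.98$.

It remains to estimate $\|\hat z-\hat z'\|$ when $[j]=[j']$. Shifting a sequence by one step preserves $\tau$ and permutes the coordinates of $\hat z$ cyclically. We may therefore assume that $j=j'=0$ and $\eps\ne\eps'$. Let $k\ge1$ be the first index with $\eps_k\ne\eps_k'$.

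\textsc{Step 3.} Suppose that the types differ, so that $k\le k_0<m$. Then
\[
\frac{\hat z_{[k]}}{\hat z_{[0]}}=\rho^k\,\frac{\eps_k+r_1}{1+r_2}\qquad\text{with }|r_1|,|r_2|\le\frac{\rho^m}{1-\rho^m}\le\frac1{99}.
\]
This ratio is within $\rho^k/4$ of $\rho^k\eps_k$, and similarly for $\eps'$. The two ratios thus differ by at least $\rho^k/2$. On the set $\{|a|\le1,\ b\ge0.49\}$ the function $a/b$ is $7$-Lipschitz for the maximum norm. Hence $\|\hat z-\hat z'\|\ge\rho^{k_0}/14>\delta$, which completes the proof of (ii).

\textsc{Step 4.} Suppose that the types agree, so that $k>k_0$. We have $d,d'\in[1,2]$ and $0<t,t'\le2$, and
\[
|d-d'|\le|d^p-(d')^p|\le2^{1-k},\qquad |t-t'|\le2\sum_{i\ge k}\rho^{2i}\le4\cdot2^{-k}.
\]
Consequently $|\tau-\tau'|\le|t-t'|+4|d-d'|\le12\cdot2^{-k}$. On the other hand, the coordinate $[k]$ gives $\|z-z'\|\ge(1-3\rho^m)\rho^k\ge\rho^k/2$. Since $\|z'\|\le d'$, we obtain
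\[
\|\hat z-\hat z'\|\ge\frac{\|z-z'\|}{d}-\frac{\|z'\|}{d'}\,\frac{|d-d'|}{d}\ge\frac{\rho^k}{4}-2^{1-k}.
\]
Now (iii) follows from \eqref{eq:k0}.
\end{proof}

By Lemma \ref{lem:decode}, the set $S$ is the disjoint union of the sets $S_c=\{\hat z(\eps):\eps\text{ has type }c\}$. Moreover $\tau(\eps)$ depends only on $\hat z(\eps)$. From now on we regard $\tau$ as a function on $S$, and use $z$ also to denote a point of $\ell_p^m$.

The next lemma assigns to the points of $S$ directions which separate at a definite rate. The constant in it does not depend on $m$.

\begin{lemma}\label{lem:u}
There are $N\in\N$ and a map $u$ from $S$ to the unit sphere of $\R^N$ such that
\[
0\le\langle u(z),u(z')\rangle\le1-\tfrac1{144}\|z-z'\|\quad\text{for all }z,z'\in S.
\]
\end{lemma}

\begin{proof}
The set $S$ lies in the unit ball of a finite dimensional space. Hence there are $B\in\N$ and nested partitions $\mathcal Q_0=\{S\},\mathcal Q_1,\dots$ of $S$ such that the cells of $\mathcal Q_k$ have diameter at most $2\cdot16^{-k}$ and each cell has at most $B$ children. Label the children of each cell by distinct elements of $\{1,\dots,B\}$. Let $n_k(z)$ be the label of the cell of $\mathcal Q_k$ containing $z$, and set
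\[
\tilde u(z)=\sum_{k\ge1}4^{-k}e_{n_k(z)}\in\R^B,\qquad u(z)=\big(\tilde u(z),\sqrt{1-|\tilde u(z)|^2}\big).
\]
These are unit vectors with non-negative entries. Let $z\ne z'$, and let $k$ be the first index with $n_k(z)\ne n_k(z')$. Then $\|z-z'\|\le32\cdot16^{-k}$. The coordinate $n_k(z)$ shows that $|u(z)-u(z')|\ge\frac23\cdot4^{-k}$. Therefore $1-\langle u(z),u(z')\rangle\ge\frac29\cdot16^{-k}\ge\frac1{144}\|z-z'\|$.
\end{proof}

\section{Construction of the distance}\label{sec:norm}

\subsection{The horizontal norm}
We fix the parameters in the following order. First set
\[
b^2=\frac1{320},\qquad c_0=\frac2{\tau_0},\qquad R_1=\sqrt{2c_0},\qquad C_0=8b^2+(R_1+1)^2 .
\]
Let $k_0$ and $\delta$ be given by Lemma \ref{lem:decode} with $\vartheta=b^2/(8c_0)$. Since $\ell_p$ is uniformly convex, there is $\Delta>0$, independent of $m$, such that
\begin{equation}\label{eq:uc}
\|z\|,\|z'\|\le1\ \text{ and }\ \|z-z'\|\ge\delta/2\quad\Longrightarrow\quad\|z+z'\|\le2-\Delta .
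\end{equation}
Now fix $m>k_0$ so large that
\begin{equation}\label{eq:m}
\rho^m\le\frac1{100},\qquad 3\rho^m\le\frac\delta2,\qquad \frac{3\rho^m}{\Delta}\le\frac{b^2}{4C_0}.
\end{equation}
Finally, let $l\ge m$ be an arbitrary integer and put $\lambda=b^2/(16\pi\sqrt l)$.

Define $R:S\to[1,R_1]$ by $R(z)^2=c_0\tau(z)-b^2/2$. By Lemma \ref{lem:decode}(iii),
\begin{equation}\label{eq:slope}
|R(z)^2-R(z')^2|\le\frac{b^2}{8}\|z-z'\|\quad\text{whenever }z,z'\in S_c\text{ for some }c.
\end{equation}
Let $u$ be as in Lemma \ref{lem:u}, and let $W_c\subset\C^N$ be the complex span of $u(S_c)$. The horizontal layer is the direct sum of symplectic spaces
\[
\mathbb V=(\R^l\times\R^l)\oplus\bigoplus_c(W_c\oplus\C).
\]
The first summand has coordinates $(x,y)$ and the form $x\cdot y'-y\cdot x'$. We write $x=(z,v)\in\R^m\times\R^{l-m}$, and call $z$ the \emph{label}. The other summands are called \emph{auxiliary}. Note that $\dim\mathbb V=2n$, where $n=l+\sum_c(\dim_\C W_c+1)$ and the sum does not depend on $l$.

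Let $\mathcal G\subset\mathbb V$ consist of the following vectors, which we call \emph{letters}.
\begin{itemize}
\item[(a)] \emph{Straight letters}. These have $\|z\|\le\frac12$, $|v|_\infty\le1$ and $|y|\le\lambda$, and all their auxiliary components vanish.
\item[(b)] \emph{Loop letters} of type $c$ and sign $\sigma\in\{1,-1\}$. These are indexed by $\tilde z\in S_c$, $|v|_\infty\le1$ and $\theta\in\R$. They have $x=(\sigma\tilde z,v)$ and $y=0$, and their component in $W_c\oplus\C$ is
\[
\big(R(\tilde z)e^{i\theta}u(\tilde z),\ \sigma be^{2i\theta}\big).
\]
The remaining auxiliary components vanish.
\end{itemize}
Replacing $(\sigma,v,\theta)$ by $(-\sigma,-v,\theta+\pi)$ shows that $\mathcal G=-\mathcal G$. The set $\mathcal G$ is bounded. It spans $\mathbb V$, as one sees by adding and subtracting the letters with phases $\theta$ and $\theta+\pi$. Thus the closed convex hull $K$ of $\mathcal G$ is the unit ball of a norm on $\mathbb V$.

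\begin{remark}
The two components of a loop letter have different roles. The first one, through Lemma \ref{lem:u}, makes it costly to mix different labels of the same type. It cannot distinguish a letter from its negative, which must also belong to $K$. The second one turns at twice the speed, and makes it costly to mix signs.
\end{remark}

\subsection{Points on the unit sphere}
For $x\in\R^l$ and $t\in\R$, let $[x,t]\in\HH^n$ be the point with vertical coordinate $t$ whose only non-zero horizontal component is $x$. These points form an abelian subgroup, in which the product is addition.

\begin{proposition}\label{prop:sphere}
If $z\in S$ and $|v|_\infty\le1$, then $N_K\big([(z,v),\frac{c_0}{4\pi}\tau(z)]\big)=1$.
\end{proposition}

\begin{proof}
Let $z\in S_c$, and let $g$ be the point in the claim. Consider the curve whose velocity at time $s$ is the loop letter with parameters $\sigma=1$, $\tilde z=z$, $v$ and $\theta=2\pi s$. Its auxiliary components are closed. By Lemma \ref{lem:area} it has $4\pi A=R(z)^2+b^2/2=c_0\tau(z)$. Hence $N_K(g)\le1$.

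Suppose that $N_K(g)<1$. Then there is a curve $\gamma$ of length less than $1$ from $0$ to the horizontal part of $g$, with
\begin{equation}\label{eq:target}
4\pi A(\gamma)=c_0\tau(z)=R(z)^2+\frac{b^2}2 .
\end{equation}
We may assume that $\gamma$ is polygonal. Indeed, replace it by a fine inscribed polygon and correct the area by attaching a small square loop.

Parametrize $\gamma$ on $[0,1]$ with constant speed. Its finitely many velocities lie in the interior of $K$, which is contained in the convex hull of $\mathcal G$. Each of them is therefore a finite convex combination of letters, in which the straight letter $0$ has positive weight. We express this in probabilistic notation. Let $s$ be uniformly distributed on $[0,1]$, and let $\mathbf g$ be a random letter with finitely many values such that
\[
\dot\gamma(s)=\E[\,\mathbf g\mid s\,],\qquad \PP(\mathbf g=0)>0 .
\]
Let $E^+$ and $E^-$ be the events that $\mathbf g$ is a loop letter of type $c$ with sign $1$ and $-1$, respectively. Put
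\[
E=E^+\cup E^-,\qquad \beta=1-\PP(E^+)>0 .
\]
On $E$, let $\tilde z,\sigma,\theta$ be the parameters of $\mathbf g$, and write $R=R(\tilde z)$, $u=u(\tilde z)$ and $\phi=\theta-2\pi s$. Outside $E$ set $R=\sigma=0$. Primes will denote an independent copy of these random variables. Define
\[
U=\E\big[\|\tilde z-\tilde z'\|;\,E\cap E'\big],\qquad Q=\E\big[1-\cos(\phi-\phi');\,E\cap E'\big].
\]
Let $(\zeta,\chi)$ be the component of $\gamma$ in $W_c\oplus\C$. All auxiliary components of $\gamma$ are closed curves, and $A(\gamma)$ is the sum of the areas of its components. We estimate these in turn.

\textsc{Step 1. The number $\beta$ is small.} The expected label of $\mathbf g$ is $z$, and all labels have norm at most $1$. By Lemma \ref{lem:decode}(i) and (ii), outside $E^+$ the label is at distance more than $\delta$ from $z$. By \eqref{eq:m} it is then at distance at least $\delta/2$ from $z/\|z\|$. Let $\xi$ be a norming functional of $z$. By \eqref{eq:uc}, $\xi$ is at most $1-\Delta$ on such labels. Thus $1-3\rho^m\le\xi(z)\le1-\Delta\beta$, and \eqref{eq:m} gives
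\begin{equation}\label{eq:beta}
C_0\beta\le\frac{b^2}4 .
\end{equation}
In particular $\PP(E)\ge\frac12$.

\textsc{Step 2. The area of $\zeta$.} Since $z$ is the expected label, every $w$ in the unit ball of $\ell_p^m$ satisfies $\|w-z\|\le\E[\|w-\tilde z\|;E^+]+2\beta$. Hence $\E[\|\tilde z-z\|;E]\le U+2\beta$, and \eqref{eq:slope} yields
\begin{equation}\label{eq:R2}
\E R^2\le R(z)^2+\frac{b^2}8(U+2\beta).
\end{equation}
We have $\dot\zeta(s)=\E[Re^{i\theta}u\mid s]$, so $\int|\dot\zeta|^2\le\E R^2$. The first Fourier coefficient of $\dot\zeta$ is $a_1=\E[Re^{i\phi}u]$. Therefore
\[
|a_1|^2=\E\big[RR'\langle u,u'\rangle\cos(\phi-\phi')\big].
\]
For $a\in[0,1]$ and $\psi\in\R$ one has
\[
1-a\cos\psi\ge\max\big\{1-a,\tfrac12(1-\cos\psi)\big\}\ge\tfrac12(1-a)+\tfrac14(1-\cos\psi).
\]
We apply this with $a=\langle u,u'\rangle$. Using Lemma \ref{lem:u} and the bound $RR'\ge1$ on $E\cap E'$, we get
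\[
|a_1|^2\le(\E R)^2-\frac U{288}-\frac Q4\le\E R^2-\frac U{288}-\frac Q4 .
\]
Combine this with \eqref{eq:area} and \eqref{eq:R2}. Since $b^2/8\le1/576$, we obtain
\begin{equation}\label{eq:zeta}
4\pi A(\zeta)\le\E R^2-\frac U{576}-\frac Q8\le R(z)^2+\frac{b^2}4\beta-\frac Q8 .
\end{equation}

\textsc{Step 3. The area of $\chi$.} Averaging over $\phi'$, we find $\phi_0\in\R$ such that $\psi=\phi-\phi_0$ satisfies
\[
Q_0:=\E[1-\cos\psi;E]\le\frac{Q}{\PP(E)}\le2Q .
\]
We can write
\[
\dot\chi(s)=be^{i(4\pi s+2\phi_0)}\big(1+f(s)\big),\qquad f(s)=\E[\sigma e^{2i\psi}-1\mid s].
\]
Let $\chi_f$ be the curve with velocity $be^{i(4\pi s+2\phi_0)}f(s)$. It is closed, since it differs from $\chi$ by a circle traversed twice. The Fourier coefficients of $\dot\chi$ and $\dot\chi_f$ differ only at $k=2$. Thus \eqref{eq:area} gives
\begin{equation}\label{eq:chi0}
4\pi A(\chi)=b^2\Big(\frac12+\operatorname{Re}\int_0^1f\Big)+4\pi A(\chi_f)\le b^2\Big(\frac12+\operatorname{Re}\int_0^1f+\Big(\int_0^1|f|\Big)^2\Big).
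\end{equation}
The quantity $\sigma\cos2\psi-1$ is at most $0$ on $E^+$. It is at most $-2+4(1-\cos\psi)$ on $E^-$, and it equals $-1$ outside $E$. Hence
\[
\operatorname{Re}\int_0^1f\le-\beta+4Q_0 .
\]
Next, $|e^{2i\psi}-1|\le2|e^{i\psi}-1|$ and $|e^{i\psi}-1|^2=2(1-\cos\psi)$. By the Cauchy--Schwarz inequality, $\int|f|\le2\beta+2\sqrt{2Q_0}$, and so $(\int|f|)^2\le8\beta^2+16Q_0$. We insert these bounds in \eqref{eq:chi0}. Since $20b^2Q_0\le40b^2Q=Q/8$, we obtain
\begin{equation}\label{eq:chi}
4\pi A(\chi)\le\frac{b^2}2-b^2\beta+8b^2\beta^2+\frac Q8 .
\end{equation}

\textsc{Step 4. The remaining components.} The auxiliary components of types other than $c$ have total Euclidean length at most $(R_1+1)\beta$. By \eqref{eq:area}, they contribute at most $(R_1+1)^2\beta^2$ to $4\pi A(\gamma)$.

Only straight letters move $y$, so $|y(s)|\le\lambda\beta$ for all $s$. Moreover $y(0)=y(1)=0$ and $|\dot x|\le\sqrt l$. The component $(x,y)$ therefore contributes
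\[
-4\pi\int_0^1y\cdot\dot x\ud s\le4\pi\lambda\sqrt l\,\beta=\frac{b^2}4\beta .
\]

Adding these contributions to \eqref{eq:zeta} and \eqref{eq:chi}, and using \eqref{eq:beta}, we find
\[
4\pi A(\gamma)\le R(z)^2+\frac{b^2}2-\frac{b^2}2\beta+C_0\beta^2\le R(z)^2+\frac{b^2}2-\frac{b^2}4\beta .
\]
Since $\beta>0$, this contradicts \eqref{eq:target} and completes the proof.
\end{proof}

\subsection{The uniform measure}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $\alpha=p+q$, where $p\in(1,2)$ and $q\ge0$ is an integer. Carry out the construction above with any $l\ge m+q$. This produces a distance $d_K$ on $\HH^n$ for every sufficiently large $n$. Regard $\R^q$ as a coordinate subspace of $\R^{l-m}$, and define
\[
\Phi:\Sigma\times\R^q\to\HH^n,\qquad \Phi(h,v)=\Big[(z(h),v),\ \frac{c_0}{4\pi}t(h)\Big].
\]
We claim that
\begin{equation}\label{eq:isom}
d_K\big(\Phi(h,v),\Phi(h',v')\big)=\max\{d(h,h'),|v-v'|_\infty\}.
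\end{equation}

Put $w=v'-v$ and $g=\Phi(h,v)^{-1}\Phi(h',v')$. All letters satisfy $|v|_\infty\le1$, so $N_K(g)\ge|w|_\infty$. The straight letters show that $N_K([(0,w),0])=|w|_\infty$ for every $w$. This proves \eqref{eq:isom} when $h=h'$.

Suppose $h\ne h'$. By symmetry we may assume that $\eps=h'-h\in\mathcal P$. With $r=d(\eps)$ we have
\[
g=\delta_r\Big[(\hat z(\eps),w/r),\ \frac{c_0}{4\pi}\tau(\eps)\Big].
\]
If $|w|_\infty\le r$, Proposition \ref{prop:sphere} gives $N_K(g)=r$. If $|w|_\infty>r$, let $w_0=rw/|w|_\infty$. Then $g$ is the product of the corresponding element with $w_0$ in place of $w$ and the element $[(0,w-w_0),0]$. Hence $N_K(g)\le r+(|w|_\infty-r)=|w|_\infty$. This establishes \eqref{eq:isom}.

The image of $\Phi$ is closed, because $\Sigma\times\R^q$ is complete. Let $\mu=2^{-q}\,\Phi_*(\nu_\Sigma\otimes\mathcal L^q)$. By \eqref{eq:isom}, every ball of radius $r$ centered on the image of $\Phi$ has $\mu$-measure $2^{-q}r^p(2r)^q=r^\alpha$.
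\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:range}]
The condition $\alpha\ge1$ is necessary by Proposition \ref{prop:tan}. Non-integer values are covered by Theorem \ref{thm:main}. If $\alpha$ is an integer, take Lebesgue measure on an $\alpha$-dimensional isotropic subspace of the horizontal layer of $\HH^\alpha$. On such a subspace $d_K$ is given by the norm.
\end{proof}

\section{Regular measures in Banach spaces}

By Pisier's theorem \cite{Pis73}, a Banach space $V$ has trivial type if and only if, for every $k$ and $\eps>0$, it contains a $(1+\eps)$-isomorphic copy of $\ell_1^k$. This holds in particular if $V^\omega$ contains every $\ell_1^k$ isometrically.

\subsection{Non-trivial type}
We use two theorems of Bate.
\begin{itemize}
\item[(B1)] \cite{Bate25}: Up to isometry and rescaling, there are exactly three spaces supporting a $1$-uniform measure. They are $\R$, the group $(\Sigma,D)$, and the $\ell_1$-product of a geodesic circle of length $2$ with $\{h\in\Sigma:h_i=0\text{ for }i>0\}$.
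\item[(B2)] \cite[Theorem 1.2]{Bate22}: Let $E$ be a Borel subset of a complete metric space with $\mathcal H^1(E)<\infty$. Suppose that at almost every point the lower density of $\mathcal H^1|_E$ is positive and all its tangents are supported on an isometric copy of $\R$. Then $E$ is $1$-rectifiable.
\end{itemize}
A \emph{weighted $k$-cube} is the set $\{0,1\}^k$ with a metric $\sum_jc_j|h_j-h'_j|$, where $c_j>0$. The last two spaces in (B1) contain weighted $k$-cubes for all $k$.

\begin{lemma}\label{lem:cube}
If a weighted $k$-cube embeds isometrically in a Banach space, then so does $\ell_1^k$, linearly.
\end{lemma}

\begin{proof}
Let $f$ be the embedding, and consider the unit vectors $u_j=(f(e_j)-f(0))/c_j$. Fix a vertex $h$ with opposite vertex $\bar h$, and let $\xi$ be a norming functional of $f(h)-f(\bar h)$. Along every shortest edge path from $\bar h$ to $h$, the function $\xi\circ f$ increases at each step by the length of the step. Every edge of the cube lies on such a path. Thus $\xi(u_j)=2h_j-1$ for all $j$. Since $h$ is arbitrary, $\|\sum_ja_ju_j\|=\sum_j|a_j|$.
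\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}, (i)$\Rightarrow$(ii)]
Let $\mu$ be $1$-regular on $V$. By Proposition \ref{prop:tan}, at almost every point each tangent is $1$-uniform and embeds isometrically in $V^\omega$. By Lemma \ref{lem:cube} and (i), it cannot contain weighted cubes of all dimensions. By (B1) it is isometric to $\R$.

Cover almost all of $V$ by countably many bounded Borel sets $E$ on which the density of $\mu$ is bounded away from $0$ and $\infty$. By \cite[2.10.19]{Fed69}, $\mathcal H^1|_E=\theta\mu$, where $\theta$ is bounded, positive on $E$ and zero elsewhere. At Lebesgue points of $\theta$ in $E$, the measure $\mathcal H^1|_E$ has positive density and has the same tangents as $\mu$. By (B2), $E$ is $1$-rectifiable.
\end{proof}

\subsection{Trivial type}
Call a finite family of unit vectors $(u_j)$ \emph{$\eps$-good} if
\[
\Big\|\sum_ja_ju_j\Big\|\ge(1-\eps)\sum_j|a_j|\quad\text{for all scalars }a_j .
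\]
Normalized, disjointly supported linear combinations of an $\eps$-good family again form an $\eps$-good family.

\begin{lemma}\label{lem:james}
For $k,L\in\N$ and $\eps\in(0,1)$ there is $M\in\N$ with the following property. Let $T_0,\dots,T_L:\ell_1^M\to V$ be linear maps with $\frac1{10}\|f\|_1\le\|T_if\|\le\|f\|_1$. Then there are non-zero disjointly supported vectors $f_1,\dots,f_k\in\ell_1^M$ such that the family $(T_if_j/\|T_if_j\|)_{j\le k}$ is $\eps$-good for every $i$.
\end{lemma}

\begin{proof}
For a single map $T$ this is James's argument \cite{Jam64}. Let $M=k^r$, and suppose that the conclusion fails. Then any $k$ non-zero disjointly supported vectors with $\|Tf_j\|\le a\|f_j\|_1$ have a non-zero linear combination $f$ with $\|Tf\|\le(1-\eps)a\|f\|_1$. Starting from the basis vectors and repeating this $r$ times, we get $f\ne0$ with $\|Tf\|\le(1-\eps)^r\|f\|_1$. This is impossible for large $r$.

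For several maps, apply this result to each map in turn, each time on the span of sufficiently many vectors obtained in the previous step. That span is isometric to some $\ell_1^{M'}$, and goodness for the earlier maps is inherited.
\end{proof}

\begin{lemma}\label{lem:window}
If $V$ has trivial type, there is a sequence of unit vectors $(v_i)_{i\geq1}$ in $V$ such that, for every $k\ge2$, the family $(v_j,\dots,v_{j+k-1})$ is $(2/k)$-good for all sufficiently large $j$.
\end{lemma}

\begin{proof}
For $k\ge2$, let $M_k$ be given by Lemma \ref{lem:james} with $L=40k$ and $\eps=1/k$, and set $M_1=0$. Subspaces of finite codimension in $V$ have trivial type. By Mazur's lemma we can therefore choose inductively $(1/k)$-good families $\mathcal E_k$, consisting of $M_{k-1}+M_k$ vectors, such that
\[
\|x+y\|\ge\tfrac12\|x\|\quad\text{for all }x\in\operatorname{span}\mathcal E_k,\ y\in\operatorname{span}\mathcal E_{k+1}.
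\]
Then also $\|x+y\|\ge\frac13\|y\|$.

Fix $k$. Let $T'$ send the basis of $\ell_1^{M_k}$ to the last $M_k$ vectors of $\mathcal E_k$. Let $T''$ send it to the first $M_k$ vectors of $\mathcal E_{k+1}$. For $0\le i\le L$ put $T_i=(1-\frac iL)T'+\frac iLT''$. Since $\max\{\frac{1-a}2,\frac a3\}\ge\frac15$ for $a\in[0,1]$, these maps satisfy the assumption of Lemma \ref{lem:james}. We obtain $(1/k)$-good $k$-tuples
\[
u^i=\big(T_if_j/\|T_if_j\|\big)_{j\le k},\qquad 0\le i\le L,
\]
with $\|u^{i+1}_j-u^i_j\|\le40/L=1/k$. We call the list $u^0,\dots,u^L$ the $k$-th stage. Let $(v_i)$ be the concatenation of all stages.

Consider at most $k$ consecutive terms, the first of which lies in the $k$-th stage. They meet at most two consecutive tuples. If these are $u^i$ and $u^{i+1}$, the terms have distinct lower indices $j$, so they are within $1/k$ of distinct members of $u^i$. They thus form a $(2/k)$-good family. Otherwise they belong to the last tuple of stage $k$ and the first tuple of stage $k+1$. They are then disjointly supported combinations of $\mathcal E_{k+1}$, and the same conclusion holds. Applying this to all later stages proves the claim.
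\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:banach}, (ii)$\Rightarrow$(i) and the last claim]
Suppose that $V$ has trivial type, and let $(v_i)$ be as in Lemma \ref{lem:window}. For $N\geq1$, let $\Sigma_N=\{h\in\Sigma:h_i=0\text{ for }i<N\}$ and define
\[
F:\Sigma_N\to V,\qquad F(h)=\sum_{i\ge N}2^{-i}h_iv_i .
\]
The map $F$ is $1$-Lipschitz. Fix $k\ge2$, and suppose that $h$ and $h'$ first differ at an index $j$ which is large in terms of $k$. Separating the indices $j,\dots,j+k-1$ from the rest, we get
\[
\|F(h)-F(h')\|\ge\Big(1-\frac2k-2^{2-k}\Big)D(h,h').
\]
Hence $F$ is $2$-bi-Lipschitz if $N$ is large, and $\|F(h)-F(h')\|/D(h,h')\to1$ uniformly as $D(h,h')\to0$. It follows that $\mu=F_*(\nu_\Sigma|_{\Sigma_N})$ satisfies $\mu(B(x,r))/r\to1$ for every $x\in\spt\mu$. In particular $\mu\ll\mathcal H^1$.

Suppose that $\mu$ gives positive mass to a Lipschitz image of a subset of $\R$. By \cite[Lemma 4]{Kir94}, $\spt\mu$ then contains a bi-Lipschitz copy of a subset of $\R$ of positive measure. Near a density point, such a subset contains chains whose steps are arbitrarily small compared with the distance between their endpoints. This is impossible, since $D$ is within a factor $2$ of an ultrametric.
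\end{proof}

\begin{remark}
The space $V=\big(\bigoplus_k\ell_{1+1/k}^k\big)_{\ell_2}$ is reflexive and strictly convex, and has trivial type. Thus neither of the first two properties suffices in Theorem \ref{thm:banach}.

This example also shows that tangents cannot always be taken with values in the original target, a point left open in \cite{CS26}. The tangent spaces of the measure $\mu$ above are rescaled copies of $\Sigma$, and the tangents of the inclusion $\spt\mu\to V$ are isometric embeddings. By Lemma \ref{lem:cube} and strict convexity, none of them can take values in $V$.
\end{remark}

\end{document}
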